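# Stable phase coexistence and interface motion in an integro-differential model for active Brownian particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study motility-induced phase separation in the kinetic equation for active Brownian particles whose speed decreases linearly with the density. The Péclet number is fixed at any value in an interval just above the critical one. On every sufficiently large torus, and for every mean density between two coexistence densities, we construct a liquid–gas state and prove that it is nonlinearly stable. Its mechanical surface tension is nevertheless negative. We also compute its spectral gap, which scales as the inverse cube of the system size. We then prove a sharp-interface limit: for prepared data and a short macroscopic time, phase boundaries of arbitrary smooth shape follow a Mullins–Sekerka flow with positive coefficients. No free energy is used. Both results rest on an $L^1$ resolvent estimate that is uniform in the size of the system.

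## 1. Introduction

This paper concerns the large-scale behaviour of self-propelled particles that slow down in crowded regions. Their density $f(t,\mathbf x,\theta)$ in position and orientation is modelled by
$$
\partial_t f+\mathrm{Pe}\,\nabla\cdot[f(1-\rho)\mathbf e(\theta)]=D_e\Delta f+\partial_\theta^2f,\qquad \rho=\int_0^{2\pi}f\,\mathrm d\theta, \tag{1.1}
$$
on a two-dimensional torus. Here $\mathbf e=(\cos\theta,\sin\theta)$, $\mathrm{Pe}$ is the Péclet number and $D_e>0$ is a diffusion coefficient. The equation was derived formally from repulsive active Brownian particles in [21, 5]. Its purpose is to explain why such particles separate into a liquid and a gas without attracting each other. A constant state is unstable to long waves when $2D_e+\mathrm{Pe}^2(1-\rho)(1-2\rho)<0$, and such densities exist exactly when $\mathrm{Pe}>4\sqrt{D_e}$.

Bruna, Burger, Esposito and Schulz [4] proved that (1.1) has a unique global weak solution for nonnegative $L^2$ data with $\rho\le1$. Alasio, Guerand and Schulz [1] proved smoothness, and convergence to a constant for small $\mathrm{Pe}$. They left the long-time behaviour in the phase-separating regime open. Coti Zelati, Ertzbischoff and Gérard-Varet [6] analysed the linear stability of constant states. Separated states are seen in simulations [5], and have been computed for the model with two orientations [14]. We know of no proof that (1.1) has stable coexisting phases, or that their boundaries obey a macroscopic law.

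Neither property can be taken for granted. Simulations of active particles give a *negative* mechanical surface tension together with stable interfaces [3], and the interpretation of this quantity is debated [16]. Formal calculations for active field theories show that several distinct tensions exist, and that activity can destabilise an interface or reverse Ostwald ripening [9, 22].

For passive systems the corresponding questions are well understood. Planar fronts are stable for the Cahn–Hilliard equation [15, 12], and fronts are stable for a Vlasov–Fokker–Planck mixture [8]. Cahn–Hilliard interfaces follow the Mullins–Sekerka flow [17, 2]. These models have a free energy, and none is known for (1.1) in the phase-separating regime.

We prove stability and the Mullins–Sekerka law for (1.1) when $\mathrm{Pe}$ lies in an interval $(4\sqrt{D_e},(4+c)\sqrt{D_e})$. Near the threshold, a formal expansion leads to the Cahn–Hilliard equation [20]. This does not settle the matter, because we fix $\mathrm{Pe}$ and let the system size $L$ tend to infinity. The non-variational terms then keep a fixed size, while the spectral gap closes like $L^{-3}$.

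Two observations overcome this difficulty. First, Euclidean invariance forces the non-variational part of the flux to vanish to second order on long-wave displacements of the interface. Second, on the remaining modes this part is small in $L^1$ across the interface, and the $L^1$ norm of a flux controls the chemical potential on all length scales. Our method does not reach large Péclet numbers.

Section 2 states the results. Section 3 constructs the stationary states by spatial dynamics, following the approach of Kirchgässner [13], and Section 4 proves their stability. Section 5 treats curved interfaces. It combines a first-order matched expansion, as in [17, 2], with an inner–outer gluing in the spirit of [7]. Auxiliary linear estimates are proved in two appendices.

## 2. Preliminaries and main results

Define $\varepsilon>0$ by
$$
a:=\mathrm{Pe}/\sqrt{D_e}=4\sqrt{1+\varepsilon^2}.
$$
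We measure length in units of $\sqrt{D_e}/\varepsilon$ and time in units of $\varepsilon^{-4}$. We set $F=2\pi f$ and write $\langle\cdot\rangle$ for the average in $\theta$. Then (1.1) becomes
$$
\mathcal N(F):=\partial_tF+\varepsilon^{-3}a\nabla\cdot[(1-\rho)F\mathbf e]-\varepsilon^{-2}\Delta F-\varepsilon^{-4}\partial_\theta^2F=0,\qquad\rho=\langle F\rangle, \tag{2.1}
$$
for $\mathbf x=(x,y)\in\mathbb T_L^2=(\mathbb R/L\mathbb Z)^2$. The torus of side $2\pi$ used in [4] corresponds to $L=2\pi\varepsilon/\sqrt{D_e}$.

Let $\Pi$ be the projection onto angular modes of order at least two, and let $Q[s]=\langle \mathbf e\otimes\mathbf e\,s\rangle$. We introduce unknowns $\varphi,b,w$ and $s=\Pi s$ by
$$
u:=1-\rho=\tfrac14e^{\varepsilon\varphi},\qquad F=\rho-\tfrac{2\varepsilon^2}{a}\,b\cdot\mathbf e+\varepsilon^3s,\qquad b=\nabla\varphi-\varepsilon^2w.
$$
Projecting (2.1) onto the angular modes gives the equivalent system
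$$
\begin{aligned}
&u\,\partial_t\varphi=\nabla\cdot(uw),\\
&w=\varepsilon^2\partial_tb+\nabla\cdot\Sigma,\qquad \Sigma:=G(\varphi)\,\mathrm{Id}-\nabla b-a^2uQ[s],\\
&(\varepsilon^4\partial_t-\varepsilon^2\Delta-\partial_\theta^2)s+\varepsilon a\Pi(\mathbf e\cdot\nabla)(us)=2\Pi(\mathbf e\cdot\nabla)(u\,\mathbf e\cdot b).
\end{aligned}\tag{2.2}
$$
Here $G(0)=0$ and
$$
G'(\varphi)=\varepsilon^{-2}\big(1-\tfrac{a^2}2u(1-2u)\big)=(1+\varepsilon^2)\Big(\frac{e^{\varepsilon\varphi}-1}{\varepsilon}\Big)^2-1=\varphi^2-1+O(\varepsilon).
$$
The particle flux is $\varepsilon uw$, and $\Sigma$ is the stress tensor, including the swim stress. The *mechanical surface tension* of an interface normal to the $x$-axis is the Kirkwood–Buff integral $\gamma=\int(\Sigma_{22}-\Sigma_{11})\,\mathrm dx$ across it. We put
$$
\beta=\tfrac{17}{16},\qquad\sigma=\tfrac{\sqrt{34}}{24}.
$$

**Theorem 2.1 (Stable coexistence).** *There is $\varepsilon_0>0$ such that, for each $\varepsilon\in(0,\varepsilon_0]$, there are densities*
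$$
\rho_g=\tfrac34-\tfrac{\sqrt3}4\varepsilon+O(\varepsilon^2),\qquad\rho_l=\tfrac34+\tfrac{\sqrt3}4\varepsilon+O(\varepsilon^2)
$$
*with the following property. For every $\varpi\in(0,1)$ and every $L\ge L_0(\varepsilon,\varpi)$, equation (2.1) has a smooth positive stationary solution $F_0(x,\theta)$ of mean density $\varpi\rho_l+(1-\varpi)\rho_g$ such that:*

1. *Its density equals $\rho_l$ on a strip of width $\varpi L+O(1)$ and $\rho_g$ outside it, up to an error $Ce^{-c\varpi(1-\varpi)d}$. Here $d$ is the distance to the boundary of the strip.*
2. *On perturbations of zero mass, the linearisation $\mathcal L$ at $F_0$ has the algebraically simple eigenvalue $0$. The largest real part of the remaining spectrum is*
$$
-(1+O(\varepsilon))\,\sigma\Big(\frac{2\pi}L\Big)^3\big(\tanh\pi\varpi+\tanh\pi(1-\varpi)\big).
$$
3. *Every weak solution of the same mass that starts sufficiently close to $F_0$ in $L^2$ stays close to it, and converges exponentially to one of its translates.*
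4. *Each interface has mechanical surface tension $\gamma=-\sqrt{2/17}\,\varepsilon+O(\varepsilon^2)<0$.*

The perturbations in this theorem depend on all three variables $x,y,\theta$.

**Definition 2.2 (Mullins–Sekerka flow).** Let $\Gamma_T$ be a smooth family of finite unions of disjoint embedded closed curves, dividing $\mathbb T^2_1$ into open sets $\Omega_l(T)$ and $\Omega_g(T)$. Let $\mathbf n$ be the unit normal pointing into $\Omega_g$, let $K=\operatorname{div}\mathbf n$, and let $K_l,K_g$ be the harmonic extensions of $K$ to $\Omega_l,\Omega_g$. The family is a *Mullins–Sekerka flow with coefficients $\sigma_g,\sigma_l$* if its normal velocity is
$$
\mathcal V=\sigma_g\,\partial_{\mathbf n}K_g-\sigma_l\,\partial_{\mathbf n}K_l. \tag{2.3}
$$

**Theorem 2.3 (Sharp-interface limit).** *For each $\varepsilon\in(0,\varepsilon_0]$ there are positive constants $\sigma_g,\sigma_l=\sigma+O(\varepsilon)$ with the following property. Let $\Gamma_T$ be any smooth solution of (2.3) starting at $T=0$. There are $T_1,c,C>0$ such that, for all large $L$, equation (2.1) has a positive solution on $\mathbb T^2_L$ with*
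$$
\big|\rho(L^3T,L\mathbf x)-\rho_l\mathbf 1_{\Omega_l(T)}(\mathbf x)-\rho_g\mathbf 1_{\Omega_g(T)}(\mathbf x)\big|\le C\big(L^{-1}+e^{-cL\operatorname{dist}(\mathbf x,\Gamma_T)}\big)
$$
*for all $\mathbf x\in\mathbb T_1^2$ and $0\le T\le T_1$.*

*Remark 2.4.* The flow (2.3) preserves the area of each phase, and
$$
\frac{\mathrm d}{\mathrm dT}|\Gamma_T|=-\sigma_g\int_{\Omega_g}|\nabla K_g|^2-\sigma_l\int_{\Omega_l}|\nabla K_l|^2 .
$$
Thus interfaces shorten although $\gamma<0$. Domains of size $L$ evolve on times of order $L^3$, which is the scaling behind the $t^{1/3}$ coarsening law.

## 3. Stationary bands

Let $\varphi_*(x)=\sqrt3\tanh(x/\sqrt{2\beta})$, which solves $\beta\varphi''=\varphi^3/3-\varphi$.

**Proposition 3.1 (Existence of bands).** *For small $\varepsilon$ there are $\rho_g,\rho_l$ and stationary solutions as in Theorem 2.1 that satisfy parts 1 and 4. They have the form $(\varphi,b,w,s)=(\varphi(x),(\varphi',0),0,s_0(x,\theta))$ and are even in $\theta$. They are invariant under $(x,\theta)\mapsto(2x_0-x,\pi-\theta)$ for both endpoints $x_0$ of*
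$$
I=(-X_l,X_g),\qquad X_l=\tfrac12\varpi L+O(1),\qquad X_l+X_g=\tfrac12L.
$$
*Moreover $\varphi(0)=0$, and $m:=\varphi'>0$ on $I$. Let $X=\min(X_l,X_g)$ and let $d(x)$ be the distance to the zeros of $\varphi$. With constants independent of $\varepsilon,X_l,X_g$:*

*(a) $m$, $s_0$ and their first twenty $x$-derivatives are $O(e^{-cd})$, and $|\varphi^2-3|\le C(\varepsilon+X^{-1}+e^{-cd})$.*

*(b) $-\beta m''+Vm=0$, where $V$ is a function of $\varphi$ and $V-(\varphi^2-1)=O(\varepsilon)$ in $C^{20}$.*

*(c) $\varphi-\varphi_*\to0$ uniformly on $I$ as $\varepsilon+X^{-1}\to0$. Up to $O(\varepsilon+X^{-1})$, we have $\int_Im=2\sqrt3$ and $\beta\int_Im^2=12\sigma$.*

We use the centre manifold theorem in the following form [10, Ch. 2]. Consider an equation in a Hilbert space whose nonlinearity is smooth on the domain of the linear part. Suppose that the imaginary spectrum consists of finitely many eigenvalues of finite multiplicity, separated from the rest by a strip, and that the resolvent at $i\xi$ is $O(1/|\xi|)$ for large real $\xi$. Then there is a locally invariant manifold, tangent to the centre subspace, that contains all small bounded solutions. It has any prescribed finite smoothness, jointly with the parameters, and inherits reversibility.

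*Proof. Step 1 (the centre subspace).* In Steps 1 and 2 the unit of length is $\sqrt{D_e}$. Planar stationary solutions satisfy
$$
F_{xx}+F_{\theta\theta}=a\cos\theta\,(uF)_x .
$$
We regard this as an evolution equation in $x$ for $(F,F_x)\in H^1\times L^2$, even in $\theta$. Its linearisation at $a=4$, $F=3/4$ is a bounded perturbation of a self-adjoint operator with compact resolvent. So only the imaginary spectrum needs to be examined.

For a perturbation $\rho+g$ with $\langle g\rangle=0$, the linearised equation is
$$
(\partial_x^2+\partial_\theta^2)(\rho+g)=\cos\theta\,(g-2\rho)_x .
$$
Put $p=\langle g\cos\theta\rangle$. For a solution proportional to $e^{i\xi x}$, pairing with $g+2\rho$ gives
$$
\xi^2\langle|g|^2\rangle+2\xi^2|\rho|^2+\langle|g_\theta|^2\rangle\le4|\xi||p||\rho|.
$$
Since $\langle|g_\theta|^2\rangle\ge2|p|^2$, a nonzero solution has $\xi=0$.

Generalised eigenvectors correspond to solutions that are polynomial in $x$. For these, the nonzero angular modes determine $g$ from $\rho$. The second mode is $-\frac14p'\cos2\theta$ plus higher derivatives, so
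$$
p=\rho'+p''+\tfrac1{16}p''+\dots=\rho'+\beta\rho'''+\cdots .
$$
The averaged equation $\rho''=p'$ therefore says that $\rho$ is at most cubic. The centre subspace has dimension four, with coordinates $\rho,\rho',\rho'',\rho'''$.

*Step 2 (reduction to second order).* Let $\ell=\log u$ and
$$
J=-\rho'+aup,\qquad P=-\ell+a^2u\langle F\cos^2\theta\rangle-ap'.
$$
Along solutions, $J'=0$ and $P'=-J/u$. On the centre subspace, the linearisations of $J$ and $P$ are $\beta\rho'''$ and $-4\beta\rho''$. The second formula follows from $P'=-J/u$ and reflection symmetry. Hence $(\ell,\ell',P,J)$ are coordinates on the centre manifold.

We restrict to $J=0$, where $P$ is constant, and put $\tilde P=P+\ell-a^2u\rho/2$. Then $\ell''$ and $\Pi F$ are functions of $(\ell,\ell',\tilde P,a)$. They vanish on the constant states, which are given by $\ell'=\tilde P=0$. At the critical point, the linear part of $\ell''$ is $\tilde P/\beta$, and that of $\Pi F$ is a multiple of $\tilde P$. By reversibility, $\ell''$ is even in $\ell'$.

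In the units of Section 2, $\tilde P=\varepsilon^3(G(\varphi)-\mu)$ with $\mu$ constant. Taylor's formula gives
$$
\beta\varphi''=G(\varphi)-\mu+\varepsilon\mathcal R(\varphi,\varphi',\mu,\varepsilon),\qquad s_0=\mathcal S(\varphi,\varphi',\mu,\varepsilon). \tag{3.1}
$$
The functions $\mathcal R$ and $\mathcal S$ have as many derivatives as we wish, bounded uniformly in $\varepsilon$. Both are $O(|\varphi'|+|G-\mu|)$, and $\mathcal R$ is even in $\varphi'$.

*Step 3 (the phase plane).* By evenness, $B(\varphi)=\varphi'^2$ solves a regular first-order equation, which we extend to $B<0$. On $[-2,2]$,
$$
B(\varphi)=B(0)+\tfrac2\beta\big(\tfrac1{12}\varphi^4-\tfrac12\varphi^2-\mu\varphi\big)+O(\varepsilon),
$$
and this expansion can be differentiated. For $\varepsilon=\mu=0$ and $B(0)=3/(2\beta)$, we get $B=(\varphi^2-3)^2/(6\beta)$.

For nearby parameters, $B$ has nondegenerate minima at points $\varphi_l\approx-\sqrt3$ and $\varphi_g\approx\sqrt3$. Call the minimum values $-\delta_l$ and $-\delta_g$. By the inverse function theorem, $(\delta_l,\delta_g)$ can replace $(B(0),\mu)$ as parameters. We define $\rho_l,\rho_g$ as the densities corresponding to $\varphi_l,\varphi_g$ when $\delta_l=\delta_g=0$.

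For small positive $\delta_l,\delta_g$, the orbit through $\varphi=0$ is periodic. The distances to its turning points depend continuously on the parameters, with $X_l\asymp|\log\delta_l|$ and $X_g\asymp|\log\delta_g|$. Near the right turning point, $(\varphi_g-\varphi)''\ge c^2(\varphi_g-\varphi)$. Hence $\varphi_g-\varphi\le Ce^{-cx}$ on $[0,X_g]$, and the same argument applies on the left. Together with (3.1), this gives (a)–(c), with $V=\beta B''/2$.

To fix the period and the mass, define $\tilde X_l,\tilde X_g$ by
$$
\tilde X_l+\tilde X_g=|I|,\qquad\rho_l\tilde X_l+\rho_g\tilde X_g=\int_I\rho .
$$
On the square $|\log\delta_l|,|\log\delta_g|\in[c_\varpi L,CL]$, these numbers differ from $X_l,X_g$ by $O(1)$. The Poincaré–Miranda theorem gives a point where $(\tilde X_l,\tilde X_g)=\frac L2(\varpi,1-\varpi)$. This proves part 1.

*Step 4 (surface tension).* We have $\gamma=2a^2\int_IuQ_{11}[s_0]$. The last equation of (2.2) gives
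$$
4Q_{11}[s_0]=\big(\tfrac14um+O(\varepsilon e^{-cd})\big)',
$$
and the bracket vanishes on $\partial I$ by symmetry. Since $u'=\varepsilon um$, integration by parts gives $\gamma=-\frac\varepsilon8\int_Im^2+O(\varepsilon^2)$. Part 4 follows from (c). ∎

## 4. Stability

In this section, constants are independent of $\varepsilon,X_l,X_g$, provided that $\varepsilon$ and $1/X$ are small.

### 4.1. The linearised system

Consider perturbations $Z=(n,b,w,s)$ of $(\varphi,b,w,s)$ proportional to $e^{\lambda t+iky}$, so that $\nabla=(\partial_x,ik)$. With $U=4u$, the linearisation of (2.2) with source $r=(r_1,r_2,r_3)$ is
$$
\begin{aligned}
&b=\nabla n-\varepsilon^2w,\qquad\lambda n-U^{-1}\nabla\cdot(Uw)=r_1,\\
&(\varepsilon^2\lambda-\Delta)b+\nabla(G'n)-\nabla\cdot\mathbf S-w=r_2,\qquad\mathbf S:=a^2uQ[s+\varepsilon ns_0],\\
&(\varepsilon^4\lambda-\varepsilon^2\Delta-\partial_\theta^2)s+\Pi(\mathbf e\cdot\nabla)\big[\varepsilon au(s+\varepsilon ns_0)-2u(\mathbf e\cdot b+\varepsilon nm\cos\theta)\big]=r_3 .
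\end{aligned}\tag{4.1}
$$
We write $|s|^2$ for $\langle|s|^2\rangle$. Norms in $x$ are taken over one period.

The reflection symmetry splits (4.1) into an *even* and an *odd* class. In these classes $n$ satisfies Neumann and Dirichlet conditions on $\partial I$, respectively.

For a matrix $A$ with symmetric trace-free part $A^\circ$, direct integration gives
$$
|\Pi(\mathbf e\cdot A\mathbf e)|=\tfrac12|A^\circ|,\qquad Q[\Pi(\mathbf e\cdot A\mathbf e)]=\tfrac14A^\circ,\qquad|Q[s]|\le\tfrac12|s|. \tag{4.2}
$$

**Lemma 4.1 (Energy estimate).** *Let $Z$ solve (4.1) with $\operatorname{Re}\lambda\ge-1$. Then*
$$
(k^2+|\lambda|)\|n\|_2^2\le C(\|n\|_2+\|r\|_2)^2 .
$$
*Suppose in addition that $(k,\lambda)$ lies in a bounded set, and let $\omega(x)>0$ satisfy $|\omega'|+|\omega''|\le C\omega$. Then, for $j\le10$,*
$$
\|Z\|_{H^j_\omega}\le C\big(\|n\|_{L^2_\omega}+\|r\|_{H^{j+1}_\omega}\big),\qquad\|v\|_{H^j_\omega}:=\sum_{i\le j}\|\omega\,\partial_x^iv\|_2 .
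$$

*Proof.* All norms and inner products here are weighted by $\omega$, with $\omega=1$ for the first claim. Put $D=\|n\|+\|\nabla n\|+\|b\|$.

Pair the last equation of (4.1) with $s$. After integration by parts, the real part of the transport term is $O(\varepsilon)\|s\|^2$. Using $\|s_\theta\|^2\ge4\|s\|^2$ and (4.2), we obtain
$$
\|s\|\le(\tfrac1{16}+C\varepsilon)\|\nabla b\|+C(D+\|r\|),\qquad\varepsilon\|\nabla s\|\le C(\|\nabla b\|+D+\|r\|).
$$
In particular, $\|\mathbf S\|\le\frac14\|\nabla b\|+C(D+\|r\|)$.

Next multiply the second line of (4.1) by the conjugate of
$$
\omega^2b+n\nabla\omega^2=\nabla(\omega^2n)-\varepsilon^2\omega^2w
$$
and integrate. In the term containing $w$, use the second expression and the identity $\nabla\cdot w=\lambda n-\varepsilon mw_1-r_1$. The result is
$$
\Big|\lambda(\|n\|^2+\varepsilon^2\|b\|^2)+\varepsilon^2\|w\|^2+\|\nabla b\|^2+(\mathbf S,\nabla b)\Big|\le CD\big(\|\nabla b\|+\varepsilon\|w\|+D+\|r\|\big). \tag{4.3}
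$$
Taking real parts gives $\varepsilon\|w\|+\|\nabla b\|\le C(D+\|r\|)$.

Integration by parts in $\|\nabla n\|^2=(\nabla n,b)+\varepsilon^2(\nabla n,w)$ gives
$$
D\le\vartheta\|\nabla b\|+C\varepsilon^2\|w\|+C_\vartheta\|n\|\qquad\text{for every }\vartheta>0.
$$
Therefore
$$
D+\|\nabla b\|+\varepsilon\|w\|+\|s\|+\varepsilon\|\nabla s\|\le C(\|n\|+\|r\|). \tag{4.4}
$$
This and (4.3) prove the first claim.

For the second, differentiate (4.1) in $x$. Derivatives of $u$ are $O(\varepsilon)$, so each commutator is bounded by the left side of (4.4) for a lower derivative of $Z$. Induction bounds $(n,b,s)$ in $H^j_\omega$ by $\|n\|+\|r\|_{H^j_\omega}$, with one extra derivative for $b$. The second line of (4.1) then bounds $w$. ∎

Set $H_k=-\beta\partial_x^2+\beta k^2+V$.

**Lemma 4.2 (Structure of the flux).** *Solutions of (4.1) satisfy*
$$
Uw=\nabla H_kn+\varepsilon\mathcal EZ-r_2-\nabla\cdot Q[r_3]. \tag{4.5}
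$$
*Here $\mathcal E$ is a differential operator of order at most three, polynomial in $(k,\lambda)$, whose coefficients and their derivatives are uniformly bounded. For bounded $(k,\lambda)$,*
$$
|\mathcal EZ|\le C\Big(\sum_{j\le2}|\partial_x^j\nabla Z|+|w|+e^{-cd}|Z|\Big). \tag{4.6}
$$
*Moreover, let*
$$
Z^a=(m,\nabla m,0,\partial_xs_0-ik\partial_\theta s_0)
$$
*and let $r^a$ be its source in (4.1). Then $r^a$, $\mathcal EZ^a$ and their first ten derivatives are $O((k^2+|\lambda|)e^{-cd})$.*

*Proof.* Apply $Q$ to the last line of (4.1). Since $Q[-s_{\theta\theta}]=4Q[s]$ and $u=\frac14+O(\varepsilon)$, we get
$$
\mathbf S=\tfrac18(\nabla b)^\circ+Q[r_3]+\varepsilon\mathcal E_1Z,
$$
where $\mathcal E_1$ has order two and bounded coefficients. Insert this and $b=\nabla n-\varepsilon^2w$ in the second line. The identities $\nabla\cdot(\nabla^2n)^\circ=\frac12\nabla\Delta n$ and $G'-V=O(\varepsilon)$ give (4.5). Each error term is a derivative, or a multiple of $\nabla n$ or of $w$. Derivatives of the coefficients are $O(e^{-cd})$, which gives (4.6).

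Now regard the band as a solution on $\mathbb R^2$. Translating and rotating it produces two exact stationary solutions of the linearised equation:
$$
Z_{\rm tr}=(m,(m',0),0,\partial_xs_0),\qquad Z_{\rm rot}=yZ_{\rm tr}+(0,(0,m),0,-\partial_\theta s_0).
$$
We have $e^{iky}Z^a=Z_{\rm tr}+ikZ_{\rm rot}+O(k^2)$. Hence, at $\lambda=0$, the polynomial $r^a$ is divisible by $k^2$. Since $H_km=\beta k^2m$, identity (4.5) shows that the same holds for $\mathcal EZ^a$. All coefficients of both polynomials are $O(e^{-cd})$. ∎

**Lemma 4.3 (Frequencies away from zero).** *For every $\eta_1>0$ there is $\eta_2>0$ with the following property. If $\varepsilon+X^{-1}\le\eta_2$, $\operatorname{Re}\lambda\ge-\eta_2$ and $k^2+|\lambda|\ge\eta_1$, then $\|n\|_2\le\eta_2^{-1}\|r\|_{H^6}$.*

*Proof.* Otherwise there is a sequence of solutions with $\|n\|_2=1$, $r\to0$ in $H^6$, $\varepsilon+X^{-1}\to0$ and $\operatorname{Re}\lambda\ge-o(1)$. By Lemma 4.1, $k$, $\lambda$ and $\|Z\|_{H^5}$ are bounded. With $\mu=H_kn$, Lemma 4.2 gives $\lambda n=\Delta\mu+o(1)$ in $L^2$.

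The operator $-\beta\partial_x^2+\varphi_*^2-1$ on $\mathbb R$ is nonnegative, because it annihilates $\varphi_*'>0$. Proposition 3.1 and a slowly varying partition of unity give $(n,\mu)\ge\beta k^2-o(1)$. Pairing the equation with $\mu$ now gives $\nabla\mu\to0$. Pairing it with $n$ gives $\lambda\to0$. Finally,
$$
|k|(\beta k^2-o(1))\le|k|\,\|\mu\|_2\to0,
$$
so $k\to0$. This contradicts $k^2+|\lambda|\ge\eta_1$. ∎

### 4.2. The low-frequency estimate

Define
$$
\kappa^2=k^2+\tfrac\lambda2,\qquad\hat\kappa=|k|+|\lambda|^{1/2}+L^{-1},\qquad\eta=\varepsilon+\hat\kappa+X^{-1},\qquad\|v\|_*=\|v'\|_1+\hat\kappa\|v\|_1,
$$
with $\operatorname{Re}\kappa\ge0$. Note that $\|v\|_\infty\le\|v\|_*$. For a small absolute constant $c_0$, we distinguish three cases.

- **(A)** Either class, with $|\kappa|\ge c_0/L$, $|\arg\kappa|\le\pi/3$ and $k^2+|\lambda|\le10|\kappa|^2$.
- **(B)** The odd class, with $k^2+|\lambda|\le10c_0^2/L^2$.
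- **(C)** The even class, with $k=0$ and $|\lambda|\le10c_0^2/L^2$.

In cases (A) and (B), let $\Xi$ solve $-\Xi''+\kappa^2\Xi=\delta_0$ on $I$, with the boundary conditions of the class. Its value $\Xi_0=\Xi(0)$ satisfies
$$
\Xi_0^{-1}=\kappa(\tanh\kappa X_l+\tanh\kappa X_g) \tag{4.7}
$$
in the even class. In the odd class, $\coth$ replaces $\tanh$.

The mode $Z^a$ is odd. In the odd class we put $\tilde Z=Z^a$, $\tilde m=m$ and $\varsigma=0$. In the even class we cut off $m$ and the last component of $Z^a$ within distance one of $\partial I$, and extend them evenly. This defines $\tilde m$ and $\tilde Z$, with $b=\nabla\tilde m$ and $w=0$, and we put $\varsigma=e^{-cX}$. After decreasing $c$, the last assertion of Lemma 4.2 holds for $\tilde Z$ with $k^2+|\lambda|+\varsigma$ in place of $k^2+|\lambda|$.

We decompose a solution and its source as
$$
Z=\xi\tilde Z+Z^\perp,\qquad Z^\perp=(\nu,b^\perp,w,s^\perp),\qquad\int_I\nu\tilde m=0,\qquad Ur_1=\zeta U\tilde m+S+\nabla\cdot E,
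$$
where $\xi,\zeta\in\mathbb C$. We measure them by
$$
\begin{aligned}
\mathsf r&=\hat\kappa^{-1}\|S\|_{W^{9,1}}+\|(E,r_2,r_3)\|_{W^{9,1}},\\
q&=(k^2+|\lambda|+\varsigma)|\xi|+|\zeta|+\mathsf r,\\
A&=(k^2+|\lambda\Xi_0|+\varsigma)|\xi|+|\zeta\Xi_0|.
\end{aligned}
$$

**Proposition 4.4 (Uniform resolvent estimate).** *There is $\eta_0>0$ such that the following holds for $\eta\le\eta_0$. In cases (A) and (B),*
$$
\|\nu\|_*\le C(A+\mathsf r),\qquad\big|\sigma k^2\xi+(\lambda\xi-\zeta)\Xi_0\big|\le C(\eta A+\varsigma|\xi|+\mathsf r). \tag{4.8}
$$
*In case (C),*
$$
L|\lambda\xi-\zeta|+\|\nu\|_*\le Cq. \tag{4.9}
$$

*Proof. Step 1 (regularity of the remainder).* We first show that
$$
\sum_{j\le3}\|\partial_x^j\nabla Z^\perp\|_1+\|e^{-cd}Z^\perp\|_1+\|(b^\perp,w,s^\perp)\|_1\le C(\|\nu\|_*+q). \tag{4.10}
$$
The source of $Z^\perp$ is $O(q)$ in $W^{8,1}$. Lemma 4.1 with $\omega\asymp e^{-cd/2}$ gives $\|Z^\perp\|_{H^6_\omega}\le C(\|\nu\|_\infty+q)$.

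Each component of $\nabla Z^\perp$ solves (4.1) with the differentiated source, plus commutators that carry a factor $e^{-cd}$. Apply Lemma 4.1 to it with weights $\omega_z\asymp e^{-c\operatorname{dist}(\cdot,z)/4}$, and integrate in $z$. The previous bound controls the commutators, so
$$
\int\|\nabla Z^\perp\|_{H^3_{\omega_z}}\mathrm dz\le C\int\|\nabla\nu\|_{L^2_{\omega_z}}\mathrm dz+C(\|\nu\|_\infty+q).
$$
Interpolation on unit intervals gives, for every $\vartheta>0$,
$$
c\|v\|_1\le\int\|v\|_{L^2_{\omega_z}}\mathrm dz\le\vartheta\|v'\|_1+C_\vartheta\|v\|_1. \tag{4.11}
$$
Taking $\vartheta$ small bounds the first two terms of (4.10). The bound for $w$ follows from (4.5) and (4.6). The bounds for $b^\perp$ and $s^\perp$ follow from the first and last equations of (4.1).

*Step 2 (the chemical potential).* Put $\mu=H_kn$. Lemma 4.2 and (4.10) give
$$
Uw=\nabla\mu+E_1,\qquad\|E_1\|_1\le C\varepsilon(\|\nu\|_*+q)+C\mathsf r. \tag{4.12}
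$$
Lemma A.1, the symmetry of $H_k$ and the identity $H_0m=0$ give
$$
\|\nu\|_*\le C(\|\mu\|_*+q),\qquad\int_I\mu\tilde m=\beta k^2\xi\int_I\tilde m^2+O\big(\varsigma(|\xi|+\|\nu\|_*)\big). \tag{4.13}
$$

*Step 3 (cases (A) and (B)).* The mass equation in (4.1) now reads
$$
-\mu''+\kappa^2\mu=(\zeta-\lambda\xi)U\tilde m+\nabla\cdot(E+E_1)+S-\lambda(U\nu-\tfrac12\mu).
$$
In the last term,
$$
U\nu-\tfrac12\mu=(U-\tfrac12V)\nu+\tfrac\beta2\Delta\nu-\tfrac12\xi H_k\tilde m,\qquad|U-\tfrac12V|\le C(\eta+e^{-cd}).
$$
Since $|\lambda|\le\hat\kappa^2$, estimate (4.10) gives
$$
\hat\kappa^{-1}\|\lambda(U\nu-\tfrac12\mu)\|_1\le C\eta(\|\nu\|_*+q).
$$
In the first term, write $U\tilde m=M\delta_0+E_2'$, where $M=\int_IU\tilde m$ and $\|E_2\|_1\le C$.

By Lemma A.2, $1\le C\eta|\Xi_0|$. Hence $|\zeta|+|\lambda\xi|\le C\eta A$ and $q\le CA+\mathsf r$. The same lemma now yields
$$
\|\mu-(\zeta-\lambda\xi)M\Xi\|_*\le C\eta(\|\nu\|_*+A)+C\mathsf r. \tag{4.14}
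$$
As $\|\Xi\|_*\le C|\Xi_0|$, the first inequality of (4.13) gives $\|\nu\|_*\le C(A+\mathsf r)$ for small $\eta$.

Finally, insert (4.14) in the second relation of (4.13). Since $|\Xi'|\le C\eta|\Xi_0|$, we have $\int_I\Xi\tilde m=M\Xi_0(1+O(\eta))$. Proposition 3.1(c) gives $\beta\int_I\tilde m^2=M^2(\sigma+O(\eta))$. This proves (4.8).

*Step 4 (case (C)).* The normal fluxes vanish on $\partial I$. Integrate the mass equation first over $I$, and then from an endpoint. This gives
$$
L|\lambda\xi-\zeta|+\|w_1\|_1\le C(L|\lambda|\|\nu\|_1+\mathsf r)\le C(c_0^2\|\nu\|_*+\mathsf r).
$$
Now (4.12) bounds $\|\mu'\|_1$, and the second relation of (4.13) fixes the additive constant in $\mu$. Since $\hat\kappa L\le2$, we obtain
$$
\|\nu\|_*\le C(c_0^2+\eta)\|\nu\|_*+Cq,
$$
with $C$ independent of $c_0$. This proves (4.9). ∎

### 4.3. Proof of Theorem 2.1

It remains to prove parts 2 and 3. We take $L$ so large that $X^{-1}\le\varepsilon/2$ and $\varsigma\le\varepsilon L^{-4}$.

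*Step 1 (reduction to low frequencies).* The operator $\mathcal L$ is a first-order perturbation of a constant-coefficient Laplacian. It has compact resolvent and generates an analytic semigroup. Let $\lambda$ be an eigenvalue with $\operatorname{Re}\lambda\ge-c_0^2/L^2$. We may assume that the eigenfunction lies in one class and has one wavenumber $k\in(2\pi/L)\mathbb Z$. By Lemma 4.1, $n\ne0$. If $\varepsilon_0$ is small, Lemma 4.3 gives $\eta\le\eta_0$. One of the cases (A)–(C) therefore applies, with $\zeta=\mathsf r=0$.

*Step 2 (planar modes).* Let $k=0$.

In case (A), $|\lambda\Xi_0|\gg\varsigma$, so (4.8) gives $\xi=0$ and $\nu=0$.

In case (C), zero mass means $\int_IUn=0$, so $|\xi|\le CL\|\nu\|_*$. Then (4.9) gives $\|\nu\|_*\le CL^{-1}\|\nu\|_*$, and again $n=0$.

In case (B), (4.8) gives $\lambda\xi=0$ and $\nu=0$. Thus $\lambda=0$, and the eigenfunction is a multiple of $Z_{\rm tr}$. A generalised eigenfunction would solve (4.1) with $\lambda=0$, $|\zeta|=1$ and $\mathsf r\le C$. Then (4.8) would give $|\Xi_0|\le C$, whereas $\Xi_0\ge X/2$. So the eigenvalue $0$ is simple.

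*Step 3 (capillary modes).* Let $k\ne0$. We are in case (A), and $\xi\ne0$. By (4.8),
$$
\lambda=-\sigma k^2\Xi_0^{-1}(1+O(\eta)).
$$
In particular $|\lambda|\le C\eta k^2$, so we may replace $\kappa$ by $|k|$ in (4.7). The lower bound on $\operatorname{Re}\lambda$ then forces $k\to0$ as $L\to\infty$, and hence $\eta\le2\varepsilon$. The largest of the numbers $-\sigma k^2\Xi_0^{-1}|_{\lambda=0}$ occurs in the even class at $|k|=2\pi/L$. Call it $\lambda_*$.

It remains to find an eigenvalue near $\lambda_*$. For this class and wavenumber, and for $|\lambda-\lambda_*|\le|\lambda_*|/2$, consider (4.1) with $r=(\zeta\tilde m,0,0)$. We prescribe $\xi=1$ and treat $\zeta$ as an unknown. This problem is Fredholm of index zero, and it is injective by (4.8). It therefore defines an analytic function $\zeta(\lambda)$, and (4.8) gives
$$
|\zeta(\lambda)-(\lambda-\lambda_*)|\le C\varepsilon|\lambda_*|.
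$$
By Rouché's theorem, $\zeta$ has a zero. This proves part 2.

*Step 4 (nonlinear stability).* We use the principle of linearised stability for a curve of equilibria of a semilinear parabolic equation [11, §5.1], [18]. If $0$ is a simple eigenvalue and the remaining spectrum has negative real part, then nearby solutions stay close and converge exponentially to a point of the curve. The nonlinearity in (2.1) is smooth from $H^2$ to $H^1$. The principle therefore gives part 3 for perturbations that are small in $H^2$.

For an $L^2$ perturbation, $v=F-F_0$ solves a heat equation with source
$$
-\varepsilon^{-3}a\nabla\cdot\big[((1-\rho)v-\langle v\rangle F_0)\mathbf e\big],
$$
and $0\le\rho\le1$ by [4]. Duhamel's formula improves $L^2$ to $L^\infty$, and then to $H^2$, in finitely many steps. Thus $\|v(1)\|_{H^2}\le C_{\varepsilon,L}\|v(0)\|_{L^2}$ for small data, and part 3 follows. ∎

## 5. Extension to curved interfaces

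We now fix $\varepsilon$ and the flow $\Gamma_T$, and constants may depend on both. We choose a small $\delta$, then a small $T_1\le\delta^3$, and then a large $L$. Put $R=\delta L$. Unless stated otherwise, $C$ is independent of these choices and $C_\delta$ depends only on $\delta$.

From now on, $F_0=\rho_0+g_0$ is the band with $\varpi=\frac12$ and period $30R$, restricted to $I$. A function is *localised* if it and its derivatives decay exponentially away from the interface. By elliptic regularity, $\rho_0'$ and $g_0$ are localised. Errors of size $e^{-c\sqrt R}$ are absorbed without comment.

For $F=\rho+g$ with $\langle g\rangle=0$, the angular average of $\mathcal N(F)$ is
$$
\partial_t\rho+\nabla\cdot J,\qquad J=-\varepsilon^{-2}\nabla\rho+\varepsilon^{-3}a(1-\rho)\langle g\mathbf e\rangle .
$$
A *source* is a triple $\mathsf y=(S,E,W)$, where $S,E$ are independent of the angle and $\langle W\rangle=0$. In equations it stands for $S+\nabla\cdot E+W$.

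All functions will be periodic in $t$ with period $4T_1L^3$. Equations are required to hold only in the *window* $0\le t\le T_1L^3$. We may therefore assume that every source has zero time average. Indeed, we can subtract its average times a smooth bump in $t/(T_1L^3)$ supported outside the window. This operation is uniformly bounded in the norms below.

### 5.1. The equation near the interface

Near each component of $L\Gamma_0$, let $z$ be the signed distance and $y$ the arclength. Let $\vartheta_0(y)$ be the angle of $\mathbf n$, and put $\alpha=\theta-\vartheta_0$. We orient the curve so that its curvature is $K_0=\vartheta_0'=O(1/L)$.

Let $v_{\tau kj}(z)$ be the Fourier coefficients of $v$ in $(t,y,\alpha)$, and now put $\hat\kappa=|k|+|\tau|^{1/2}+R^{-1}$. Define
$$
[v]_N=\sum_{\tau,k}\Big(\sum_j\Big(\sum_{i\le N}(1+\hat\kappa+|j|)^{N-i}\|\partial_z^iv_{\tau kj}\|_{L^1}\Big)^2\Big)^{1/2}.
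$$
Fix $N=12$. The unknown $\mathsf x=(h,\nu,g)$ consists of a height $h(t,y)$, a density $\nu$, and a function $g$ of zero angular mean. We use the norms
$$
\begin{aligned}
\|\mathsf x\|_{\rm in}&=\sum_{\tau,k}\Big(\hat\kappa^2+\frac{|\tau|}{\hat\kappa}\Big)(1+\hat\kappa)^{N+4}|h_{\tau k}|+[\hat\kappa\nu]_{N+1}+[\partial_z\nu]_{N+1}+[g]_{N+2},\\
\|\mathsf y\|_{\rm in}&=[(1+\hat\kappa^{-1})S]_N+[E]_{N+1}+[W]_N .
\end{aligned}
$$
Omitting the weight $|\tau|/\hat\kappa$ defines the *weak norm* of $\mathsf x$.

**Lemma 5.1 (The flat problem).** *Let*
$$
\mathcal D_0\mathsf x=(\partial_t-\mathcal L)(\nu+g-h\,\partial_zF_0+h_y\,\partial_\alpha F_0).
$$
*For sources of zero time average supported in $|z|\le6R$, the equation $\mathcal D_0\mathsf x=\mathsf y$ has a solution, linear in $\mathsf y$, with $\|\mathsf x\|_{\rm in}\le C\|\mathsf y\|_{\rm in}$.*

*Proof.* Extend $\mathsf y$ oddly, and fix $\tau\ne0$ and $k$. The equation $(i\tau-\mathcal L)v=\mathsf y$ is (4.1) with $\lambda=i\tau$. There $Ur_1$, $r_2$ and $r_3$ are constant multiples of $S+\nabla\cdot E$, $\langle W\mathbf e\rangle$ and $\Pi W$. The problem has index zero, so an a priori estimate suffices.

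The explicit Green function of each angular mode gives
$$
[v]_{i+2}\le C\big[(1+\partial_t-\varepsilon^{-2}\Delta-\varepsilon^{-4}\partial_\alpha^2)v\big]_i. \tag{5.1}
$$
For large $\hat\kappa$, the remaining terms can be absorbed, and we take $h=0$.

For $\hat\kappa$ bounded above and away from zero, we again take $h=0$. Lemmas 4.1 and 4.3 and elliptic regularity give $\|v\|_{H^7}\le C\|(i\tau-\mathcal L)v\|_{H^6}$. This estimate survives conjugation by the weights $\omega_z$ if their decay rate is small. Integrating in $z$ and using (4.11) bounds $\|v\|_1$. Then (5.1) and interpolation bound the full norm.

For small $\hat\kappa$, case (A) or (B) applies, and we take $h=-\xi$. The identity
$$
\Xi_0^{-1}=|\Xi_0|^{-2}\int_I(|\Xi'|^2+\kappa^2|\Xi|^2)
$$
shows that $\operatorname{Re}(i\tau\Xi_0)\ge0$. Hence $|\sigma k^2+i\tau\Xi_0|\ge c(k^2+|\tau\Xi_0|)$, and (4.8) gives $A\le C\mathsf r$. Also $|\Xi_0|\ge c/\hat\kappa$ by Lemma A.2. Since $|\tau|\ge(T_1L^3)^{-1}\ge R^{-3}$, we have $\hat\kappa^2\le C(k^2+|\tau|/\hat\kappa)$. This bounds $h$.

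Finally, (4.8) and (4.10) bound $\hat\kappa\nu$, $\partial_z\nu$ and $g$ in $L^1$. Applying (5.1) to these three functions and interpolating gives the higher derivatives. ∎

We next let $h$ move the coordinates. Fix a cutoff $\chi$ supported in $(-1,1)$ and equal to one on $[-\frac12,\frac12]$. Set
$$
\Theta=-\arctan\frac{h_y}{1+K_0h},\qquad\Phi=z+\chi(z/R)\,h+\chi(z/\sqrt R)\,z(\sec\Theta-1).
$$
To $\mathsf x$ we associate the function $F$ that takes the value $(F_0+\nu+g)(t,z,y,\alpha)$ at the point with normal coordinates $(\Phi,y)$ and orientation $\theta=\alpha+\vartheta_0+\chi(z/\sqrt R)\Theta$.

Let $\mathcal A(\mathsf x)$ be $\mathcal N(F)$ in these variables, with its angular average multiplied by $\Phi_z(1+K_0\Phi)/(1+K_0z)$. For $|z|\ge R$, the function $F$ does not depend on $h$, and this factor equals one.

**Lemma 5.2 (The nonlinear map).** *If $\delta+R\|\mathsf x\|_{\rm in}$ is small, then, in the inner norms,*
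$$
\|D\mathcal A(\mathsf x)-\mathcal D_0\|\le C(\delta+R\|\mathsf x\|_{\rm in}),\qquad\|D^2\mathcal A(\mathsf x)\|\le CR.
$$
*After removal of the term*
$$
-\frac{1+K_0\Phi}{1+K_0z}\,\chi(z/R)\,h_t\,\rho_0', \tag{5.2}
$$
*the first and second derivatives of $\mathcal A$ are bounded by $C$ and $CR$ with respect to the weak norm.*

*Proof.* Let $\mathcal M$ be the algebra of functions $c(t,z,y)$ with norm
$$
\sum_{\tau,k}R\hat\kappa(1+\hat\kappa)^{N+4}\|c_{\tau k}\|_{W^{N+4,\infty}}.
$$
The weight $\hat\kappa$ is subadditive and at least $1/R$. Hence $\mathcal M$ acts boundedly for the norms $[\,\cdot\,]_i$ and $[\hat\kappa^{\pm1}\,\cdot\,]_i$. For $c$ bounded in $\mathcal M$, the functions $c_y,c_{yy},c_t$ act on $[\,\cdot\,]_i$ with norm $O(1/R)$. Also, $\nu$ acts on $[\,\cdot\,]_{N+1}$ with norm at most $C\|\mathsf x\|_{\rm in}$.

The functions $h/R$ and $h_y$ are bounded in $\mathcal M$ by $R$ times the weak norm of $\mathsf x$, and $RK_0$ is $O(\delta)$ in $\mathcal M$. We treat $RK_0$ as a further variable. Then $\mathcal A$ is analytic in $(RK_0,R\mathsf x)$ on a complex ball of fixed radius, and its derivative in $\mathsf x$ at the origin is $\mathcal D_0$. By Cauchy's estimates, it suffices to show that $\|\mathcal A\|_{\rm in}\le C/R$ on this ball.

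Put $\mathsf j=1+K_0\Phi$, and let $J^\perp,J^\parallel$ be the normal and tangential components of $J$. Then
$$
\begin{aligned}
(1+K_0z)\langle\mathcal A\rangle={}&-\mathsf j\Phi_t\rho_0'+\partial_t(\mathsf j\Phi_z\nu)\\
&+\partial_z(\mathsf jJ^\perp-\Phi_yJ^\parallel-\mathsf j\Phi_t\nu)+\partial_y(\Phi_zJ^\parallel).
\end{aligned}
$$
Division by $1+K_0z$ is bounded on sources, because the gradient of this factor is $O(1/R)$.

We count the first line as $S$. The term (5.2) is controlled by the weight $|\tau|/\hat\kappa$, and this is the only use of that weight. The other time derivatives in this line are bounded using $|\tau|/\hat\kappa\le\hat\kappa$. In the second line, $[\Phi_t]_{N+1}\le C$, so $\mathsf j\Phi_t\nu$ is $O(1/R)$.

It remains to bound $J$ and $\mathcal A-\langle\mathcal A\rangle$. Every term involving $(\nu,g)$ contains $g$ or one of its derivatives, a derivative of $\nu$, or $\nu$ times a localised function. Such terms are $O(\|\mathsf x\|_{\rm in})$.

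Now let $\nu=g=0$. Only $|z|\le\sqrt R/2$ matters. There the two expressions are localised analytic functions of $h_y$, of $1+K_0h$, of the $(t,y)$-derivatives of these two, of $h_t$, and of $K_0$ and its derivatives. All arguments except the first two are $O(1/R)$. When those arguments vanish, $F$ is a rigid motion of the planar band, so both expressions vanish. They are therefore $O(1/R)$. ∎

### 5.2. The approximate solution

Let $d$ now denote the signed distance to a slowly moving curve of size $L$, and let $\vartheta$ be the angle of $\nabla d$. The function $F_0(d,\theta-\vartheta)$ has zero flux. The mean-free part of its residual is $(\Delta d)W_0+O(L^{-2})$, where
$$
W_0=-\varepsilon^{-2}\partial_zg_0-\varepsilon^{-3}a(1-\rho_0)\big(\sin\alpha\,\partial_\alpha g_0-\langle\sin\alpha\,\partial_\alpha g_0\rangle\big).
$$

**Lemma 5.3 (Gibbs–Thomson corrector).** *Up to an error exponentially small in $R$, the equation $\mathcal L\Psi=W_0$ has a bounded solution $\Psi(z,\alpha)$ on $I$ with zero linearised flux. It approaches constants $c_l$ and $c_g$ exponentially fast on the two sides. These constants are independent of $R$ and equal $\frac{\sqrt3}4\varepsilon\sigma(1+O(\varepsilon))$.*

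*Proof.* Constants in this proof are uniform in $\varepsilon$. Linearising in the curve shows that $-W_0$ corresponds, in the variables of (4.1), to the coefficient $r^{(2)}$ of $k^2$ in $r^a$. Cut off $r^{(2)}$ near $\partial I$ and extend it evenly.

Solve (4.1) with source $r^{(2)}+(\zeta\tilde m,0,0)$, with $k=\lambda=\xi=0$ and $\zeta$ unknown. This is possible by (4.9). Integration gives $\zeta=0$ and $w_1=0$, and symmetry in $\alpha$ gives $w_2=0$. Then (4.9) gives $\|n\|_*\le C$.

Comparing (4.5) for this solution with the $k^2$-coefficient of (4.5) for $Z^a$, we find
$$
(H_0n)'=\beta m'-\varepsilon(\mathcal EZ)_1+O(\varepsilon e^{-c|z|}).
$$
Take $\omega\asymp e^{c'|z|}$ with $c'$ small. Since $V\ge1$ outside a fixed interval,
$$
\|n'\|_{L^2_\omega}\le C\|(H_0n)'\|_{L^2_\omega}+C\le C\varepsilon\|Z'\|_{H^2_\omega}+C.
$$
Lemma 4.1 gives $\|Z'\|_{H^2_\omega}\le C\|n'\|_{L^2_\omega}+C$. Hence $Z'$ is localised, and by (4.1) so are $b$ and $s$.

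Integrating gives $H_0n=\beta m-\mu_0+O(\varepsilon)$ for a constant $\mu_0$. Testing with $\tilde m$ gives $\mu_0=2\sqrt3\,\sigma+O(\varepsilon)$. Both limits of $n$ are therefore $-\sqrt3\,\sigma+O(\varepsilon)$, and the density perturbation is $-\varepsilon un$.

Finally, compare the bands for $R$ and $R'\in[R,2R]$. Their profiles differ by $O(e^{-cR})$ on the shorter interval. This follows from (3.1) and Grönwall's inequality for $|z|\le c'R$, and from exponential decay elsewhere. Cut off the longer corrector to its limiting constants and apply (4.9) to the difference. The limits differ by $O(e^{-cR})$, so they converge exponentially as $R\to\infty$. ∎

For $i\in\{g,l\}$, let $D_i=2+O(\varepsilon)$ be the value of $G'$ in phase $i$. We define
$$
\sigma_i=\frac{c_iD_i}{\rho_l-\rho_g}=\sigma+O(\varepsilon),\qquad\mathcal P_iv=v-\varepsilon a(1-2\rho_i)\,\mathbf e\cdot\nabla v.
$$
At the constant state $\rho_i$, the perturbation $\mathcal P_iv$ has linearised flux $-D_i\nabla v$. The mean-free part of its linearised residual contains only derivatives of $v$ of order at least two.

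For small $T$, the curve $\Gamma_T$ is a normal graph over $\Gamma_0$ of height $O(T)$. Extend the height smoothly to $T<0$, cut it off on the scale $T_1$, and repeat it periodically. We keep the notation $\Gamma_T$ for this periodic family, which solves (2.3) in the window. Let $h^a$ be the height of $L\Gamma_{t/L^3}$, and let $d,\vartheta$ refer to this curve.

Let $\chi_g$ be a smooth step, zero on $(-\infty,0]$ and one on $[1,\infty)$, and put $\chi_l(z)=\chi_g(-z)$. With $K$ evaluated at the nearest point of the curve, define
$$
F^a=\Big(F_0+\frac KL\big(\Psi-c_g\chi_g-c_l\chi_l\big)\Big)(d,\theta-\vartheta)+\frac1L\sum_{i=g,l}\chi_i(d)\,c_i\,\mathcal P_i\big[K_i(\cdot/L)\big].
$$
At distance of order $R$ from the curve, the first term is cut off to the constants $\rho_g,\rho_l$. Near the curve, $F^a$ corresponds to an element $\mathsf x^a=(h^a,\nu^a,g^a)$ with
$$
\|(0,\nu^a,g^a)\|_{\rm in}\le C/L,\qquad R\|\mathsf x^a\|_{\rm in}\le C(\delta+T_1/\delta). \tag{5.3}
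$$
The weak norm of $h^a$ is at most $CT_1/(\delta R)$.

By Lemma 5.3, the terms of order $1/L$ in $\mathcal N(F^a)$ cancel. Its mean-free part is a localised $O(L^{-2})$ term plus $O(L^{-3})$. Up to errors of the same two kinds,
$$
J=-L^{-2}\sum_i\chi_i(d)\,c_iD_i\,(\nabla K_i)(\cdot/L).
$$
The functions $K_i$ are harmonic. Apart from the divergence of these errors, $\langle\mathcal N(F^a)\rangle$ therefore equals
$$
-L^{-2}\Big(\mathcal V\rho_0'+\sum_i\chi_i'\,c_iD_i\,\partial_{\mathbf n}K_i\Big)
$$
plus a localised $O(L^{-3})$ term and an $O(L^{-4})$ term. The bracket has zero integral in $d$ exactly when (2.3) holds. In the window it is thus the derivative of a localised function, and we count it as part of $\nabla\cdot E$. All these terms are smooth in $(y/L,t/L^3)$.

### 5.3. Gluing

Away from the interface we use
$$
\begin{aligned}
\{v\}_N&=\sum_\tau\big\|(1+|\tau|^{1/2}+|\nabla|+|\partial_\theta|)^Nv_\tau\big\|_{L^2},\\
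\|\nu+g\|_{\rm out}&=\{(L^{-1}+|\tau|^{1/2}+|\nabla|)\nu\}_{N+1}+\{g\}_{N+2},\\
\|\mathsf y\|_{\rm out}&=L\{S\}_N+\{E\}_{N+1}+\{W\}_N .
\end{aligned}
$$
Let $\mathcal X$ consist of pairs of an inner unknown, with $(\nu,g)$ supported in $|z|\le4R$, and an outer unknown vanishing for $|z|\le R$. Let $\mathcal Y$ consist of pairs of an inner source supported in $|z|\le3R$ and an outer source vanishing for $|z|\le2R$. A pair stands for the sum of its members, and carries the sum of their norms.

For $\mathsf x\in\mathcal X$, the expression $\mathcal A(\mathsf x^a+\mathsf x)$ makes sense on the whole torus. We write it as
$$
\mathcal A(\mathsf x^a+\mathsf x)=\mathcal A(\mathsf x^a)+\mathcal D\mathsf x+\mathcal Q(\mathsf x),
$$
where $\mathcal D$ is the derivative at $\mathsf x^a$. By Section 5.2, $\mathcal A(\mathsf x^a)$ agrees in the window with a source $\mathsf y^a$ satisfying
$$
\|\mathsf y^a\|_{\mathcal Y}\le C_{\delta,T_1}L^{-2}. \tag{5.4}
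$$

We shall use the following comparison on the collar $R\le|z|\le4R$:

> **(5.5)** Each of the inner and outer norms of an unknown, with $N-1$ in place of $N$, is at most $C_\delta\sqrt L$ times the other.

One direction follows from the embedding $W^{1,1}\subset L^2$ in $z$. The other follows from the Cauchy–Schwarz inequality in $z$ and in $k$.

**Lemma 5.4 (Right inverse).** *There is a linear map $\mathcal T:\mathcal Y\to\mathcal X$, bounded uniformly in $L$, such that $\mathcal D\mathcal T\mathsf y=\mathsf y$ in the window.*

*Proof.* By a Neumann series, it suffices to solve the equation up to an error of norm at most $\frac12\|\mathsf y\|$.

*Step 1 (inner sources).* By Lemma 5.2 and (5.3), $\|\mathcal D-\mathcal D_0\|\le C\delta$ in the inner norms. Cut this difference off between $5R$ and $6R$. For small $\delta$, Lemma 5.1 and a Neumann series solve $\mathcal D\mathsf x=\mathsf y$ on $|z|\le5R$, with $\|\mathsf x\|_{\rm in}\le C\|\mathsf y\|$. This fixes $\delta$.

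Now cut off $(\nu,g)$ between $3R$ and $4R$. The commutator is a source supported there. Its components $E$ and $W$ are $O(\|\mathsf y\|/R)$ uniformly in space, together with the required derivatives. Its component $S$ satisfies $[S]_{N+1}\le C\|\mathsf y\|/R$.

On each side of the curve, write $S=\partial_zE_3+\psi\int S\,\mathrm dz$, where $\psi(z)$ is a bump of unit mass and width $R$. Then $E_3=O(\|\mathsf y\|/R)$, and the last term is $O(\|\mathsf y\|/R^2)$. The collar has area $O(RL)$, so the commutator is an outer source of norm at most $C_\delta\|\mathsf y\|$. It remains to treat outer sources.

*Step 2 (outer sources).* Let $\mathsf y$ be an outer source of norm one supported in the gas. The liquid is treated in the same way. We work with each frequency $\tau\ne0$. When $L^2|\tau|\le1$, add to $S$ a smooth bump inside the liquid, away from $|z|\le2R$, so that $\int S=0$.

Lemma B.1 gives a solution $v$ of the equation linearised at the constant $\rho_g$. On $|z|\le3R/2$, it is smooth on the scale $L$ and decays rapidly in $L^2|\tau|$. Let $v_D$ solve
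$$
(i\tau-D_g\Delta)v_D=0\ \text{ in }L\Omega_g(0),\qquad v_D=\langle v\rangle\ \text{ on }L\Gamma_0 .
$$
By elliptic regularity on the fixed domain $\Omega_g(0)$, the function $v_D$ obeys the same bounds throughout the gas.

Put $\tilde v=\chi_g(z)(v-\mathcal P_gv_D)$. A cutoff between $R$ and $3R/2$ splits $\tilde v$ into an element of $\mathcal X$ with $h=0$ and norm at most $C_\delta$. Near the interface, $\tilde v=O((1+|z|)/L)$.

To compute $\mathcal D\tilde v$, we first replace $\mathsf x^a$ by zero, and $F^a$ by $\rho_g$ in the bulk. By Lemma 5.2 in the weak norm, (5.3) and (5.5), this costs at most $C_\delta(T_1+L^{-1/2})$. The following terms are of type $E$ or $W$, with norm at most $C_\delta/L$:

- the residual of $\mathcal P_gv_D$;
- the localised terms containing $F_0-\rho_g$;
- all commutators with $\chi_g$, except $\chi_g'$ times the normal flux.

Up to a localised $O(L^{-2})$ term, this last commutator is $\chi_g'(z)$ times a function of $(t,y)$. Also, $\chi_g'-\rho_0'/(\rho_g-\rho_l)$ is the derivative of a localised function. We conclude that
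$$
\mathcal D\tilde v=\mathsf y+L^{-1}\mathsf q(t,y)\,\rho_0'(z)+O\big(C_\delta(T_1+L^{-1/2})\big).
$$
Here $\mathsf q$ has zero time average, and for every $p$,
$$
\sum_{\tau,k}(1+L|k|+L^2|\tau|)^p|\mathsf q_{\tau k}|\le C_{\delta,p}.
$$

*Step 3 (moving the interface).* Define $h$ by $h_t=\mathsf q/L$, with zero time average. Since $|\tau|\ge(T_1L^3)^{-1}$, we have $|h_{\tau k}|\le T_1L^2|\mathsf q_{\tau k}|$. So the norm of $h$ is at most $C_\delta$, while its weak norm is at most $C_\delta(T_1+L^{-1})$.

We apply Lemma 5.2 and differentiate (5.2) directly, using $K_0h^a=O(T_1)$ and $h^a_t=O(L^{-2})$. This gives
$$
\mathcal D(h,0,0)=-L^{-1}\mathsf q\,\rho_0'+O\big(C_\delta(T_1+L^{-1})\big).
$$
Adding $(h,0,0)$ to $\tilde v$ cancels the term containing $\mathsf q$. The remaining error is as small as we wish when $T_1$ is small and $L$ is large. ∎

*Proof of Theorem 2.3.* Constants may now depend on $\delta$ and $T_1$. We claim that, on any ball of radius $O(L^{-2})$ in $\mathcal X$,
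$$
\|\mathcal Q(\mathsf x_1)-\mathcal Q(\mathsf x_2)\|_{\mathcal Y}\le CL^{3/2}(\|\mathsf x_1\|+\|\mathsf x_2\|)\,\|\mathsf x_1-\mathsf x_2\|. \tag{5.6}
$$
Split $\mathcal Q$ into inner and outer parts by a cutoff between $2R$ and $3R$. Lemma 5.2 bounds the inner terms that involve only inner unknowns.

All other terms lie outside $|z|<R$, where $\mathcal Q$ is a constant multiple of $\nabla\cdot[\nu(\nu+g)\mathbf e]$. This expression has order one. By the product rule, its inner norm is controlled by the inner norms of its factors with $N-1$ in place of $N$. The same holds for the outer norms, with an extra factor $\sqrt{\log L}$ from the Sobolev inequality for $\nu$. Applying (5.5) to each factor proves (5.6).

Taking real parts, we may assume that $\mathcal T$ preserves real functions. By (5.4) and (5.6), the map
$$
\mathsf y\mapsto-\mathsf y^a-\mathcal Q(\mathcal T\mathsf y)
$$
is a contraction on a ball of radius $CL^{-2}$ in $\mathcal Y$. Its fixed point gives $\mathsf x=\mathcal T\mathsf y$ with $\mathcal A(\mathsf x^a+\mathsf x)=0$ in the window.

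The corresponding $F$ is a classical solution of (2.1) there. The correction to the height is $O(R^2L^{-2})=O(1)$, and the corrections to $\nu$ and $g$ are $o(1/L)$ uniformly. Hence $F>0$ and $\rho<1$. The stated estimate follows from the definition of $F^a$. ∎

## Appendix A. Two one-dimensional estimates

We use the notation of Section 4.2.

**Lemma A.1.** *If $\eta$ is small, $\nu$ belongs to either class and $\int_I\nu\tilde m=0$, then $\|\nu\|_*\le C\|H_k\nu\|_*$.*

*Proof.* We first show that, for $p\in\{1,\infty\}$ and $v$ in either class,
$$
\|v\|_p\le C\Big(\|H_kv\|_p+\Big|\int_Iv\tilde m\Big|\Big). \tag{A.1}
$$
The inverse of $-\beta\partial_x^2+\beta k^2+\max(V,1)$ has norm at most one on $L^p$. Hence
$$
\|v\|_p\le\|H_kv\|_p+C\|v\|_{L^p(d\le C)}.
$$
If (A.1) failed along a sequence with $\eta\to0$, local compactness would give a nonzero $v\in L^p(\mathbb R)$ with $-\beta v''+(\varphi_*^2-1)v=0$ and $\int v\varphi_*'=0$. This is impossible, because solutions independent of $\varphi_*'$ grow exponentially.

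Applying (A.1) to $\nu$ bounds $\hat\kappa\|\nu\|_1+\|\nu\|_\infty$ by $C\|H_k\nu\|_*$. To finish, apply it to $\nu'$, using $H_k\nu'=(H_k\nu)'-V'\nu$ and $\|V'\|_1+\|\tilde m'\|_1\le C$. ∎

**Lemma A.2.** *In cases (A) and (B), a solution of $-\mu''+\kappa^2\mu=\nabla\cdot E+S$ in the given class satisfies*
$$
\|\mu\|_*\le C(\|E\|_1+\hat\kappa^{-1}\|S\|_1).
$$
*Moreover, $\|\Xi\|_*\le C|\Xi_0|$ and $1+\|\Xi'\|_\infty\le C(|\kappa|+X^{-1})|\Xi_0|$.*

*Proof.* In case (A), we have $\operatorname{Re}\kappa\ge|\kappa|/2$ and $\hat\kappa\le C|\kappa|$. The first estimate follows by convolution with the periodisation of $e^{-\kappa|x|}/(2\kappa)$. In case (B), integrate twice and absorb $\kappa^2\mu$, using that $c_0$ is small.

On $[0,X_g]$, the ratio $\Xi/\Xi_0$ equals
$$
\frac{\cosh\kappa(X_g-x)}{\cosh\kappa X_g}\qquad\text{or}\qquad\frac{\sinh\kappa(X_g-x)}{\sinh\kappa X_g},
$$
according to the class. It is $O(e^{-x\operatorname{Re}\kappa})$, and its derivative is $O((|\kappa|+X_g^{-1})e^{-x\operatorname{Re}\kappa})$. The same holds on the left. Together with (4.7), this gives the remaining claims. ∎

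## Appendix B. The homogeneous phases

**Lemma B.1.** *Let $\mathcal L_i$ be the linearisation at the constant $\rho_i$, for $i\in\{g,l\}$. Let $\mathsf y$ be a source with a single frequency $\tau\ne0$, and suppose that $\int S=0$ if $L^2|\tau|\le1$. Then $(\partial_t-\mathcal L_i)v=\mathsf y$ has a solution $v=\nu+g$ with $\|v\|_{\rm out}\le C\|\mathsf y\|_{\rm out}$. At distance at least $R/2$ from the support of $\mathsf y$, and for all $j,p$,*
$$
L^j|\nabla^j\nu|+L^{j+1}\|\nabla^jg\|_{H^{N+2}_\theta}\le C_{\delta,j,p}(1+L^2|\tau|)^{-p}\|\mathsf y\|_{\rm out}.
$$

*Proof.* The proofs of Lemma 4.1 and of (4.5)–(4.6) apply to a constant profile, with $V=D_i$. For a plane wave with wave vector $\mathbf k$ and $\operatorname{Re}\lambda\ge0$, they give
$$
\lambda=-|\mathbf k|^2\big(D_i+\beta|\mathbf k|^2+O(\varepsilon)\big).
$$
Hence the symbol of $\partial_t-\mathcal L_i$, an operator in $\theta$, is invertible unless $\varrho:=|\mathbf k|+|\tau|^{1/2}$ vanishes. For large $\varrho$ it is a lower-order perturbation of the heat symbol.

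For small $\varrho$, its mean-free block is invertible. The Schur complement on the density is
$$
i\tau+D_i|\mathbf k|^2+O(\varrho|\mathbf k|^2).
$$
So the inverse has density block $O(\varrho^{-2})$, off-diagonal blocks $O(|\mathbf k|\varrho^{-2})$, and mean-free block $O(1)$. Each derivative in $\mathbf k$ lowers the order in $\varrho$ by one.

Plancherel's theorem now gives the first estimate, with the hypothesis on $\int S$ covering the mode $\mathbf k=0$. For the second, decompose the inverse dyadically in $\varrho$ and sum by parts in $\mathbf k$. At distance at least $R/2$, each summation by parts gains a factor $C_\delta/(L\varrho)$. Summing the pieces and using $\|\cdot\|_{L^1(\mathbb T_L^2)}\le L\|\cdot\|_{L^2(\mathbb T_L^2)}$ completes the proof. ∎

## References

[1] L. Alasio, J. Guerand and S. Schulz, *Regularity and trend to equilibrium for a non-local advection-diffusion model of active particles*, arXiv:2403.09282.

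[2] N. D. Alikakos, P. W. Bates and X. Chen, *Convergence of the Cahn–Hilliard equation to the Hele-Shaw model*, Arch. Ration. Mech. Anal. 128 (1994).

[3] J. Bialké, J. T. Siebert, H. Löwen and T. Speck, *Negative interfacial tension in phase-separated active Brownian particles*, Phys. Rev. Lett. 115 (2015), 098301. See also [19].

[4] M. Bruna, M. Burger, A. Esposito and S. M. Schulz, *Well-posedness of an integro-differential model for active Brownian particles*, arXiv:2111.13245.

[5] M. Bruna, M. Burger, A. Esposito and S. M. Schulz, *Phase separation in systems of interacting active Brownian particles*, arXiv:2110.07054.

[6] M. Coti Zelati, L. Ertzbischoff and D. Gérard-Varet, *Stability analysis for active Brownian particle models*, arXiv:2512.17649.

[7] M. del Pino, M. Kowalczyk and J. Wei, *On De Giorgi's conjecture in dimension $N\ge9$*, Ann. of Math. 174 (2011).

[8] R. Esposito, Y. Guo and R. Marra, *Stability of the front under a Vlasov–Fokker–Planck dynamics*, arXiv:0708.3409.

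[9] G. Fausti, E. Tjhung, M. E. Cates and C. Nardini, *Capillary interfacial tension in active phase separation*, arXiv:2103.15563.

[10] M. Haragus and G. Iooss, *Local Bifurcations, Center Manifolds, and Normal Forms in Infinite-Dimensional Dynamical Systems*, Springer, 2011.

[11] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.

[12] P. Howard, *Asymptotic behavior near planar transition fronts for the Cahn–Hilliard equation*, Phys. D 229 (2007).

[13] K. Kirchgässner, *Wave-solutions of reversible systems and applications*, J. Differential Equations 45 (1982).

[14] M. Kourbane-Houssene, C. Erignoux, T. Bodineau and J. Tailleur, *Exact hydrodynamic description of active lattice gases*, Phys. Rev. Lett. 120 (2018), 268003.

[15] T. Korvola, A. Kupiainen and J. Taskinen, *Anomalous scaling for 3d Cahn–Hilliard fronts*, arXiv:math-ph/0402026.

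[16] A. K. Omar, Z.-G. Wang and J. F. Brady, *Microscopic origins of the swim pressure and the anomalous surface tension of active matter*, arXiv:1912.11727.

[17] R. L. Pego, *Front migration in the nonlinear Cahn–Hilliard equation*, Proc. Roy. Soc. London Ser. A 422 (1989).

[18] J. Prüss, G. Simonett and R. Zacher, *On convergence of solutions to equilibria for quasilinear parabolic problems*, J. Differential Equations 246 (2009).

[19] T. Speck, *Coexistence of active Brownian discs: Van der Waals theory and analytical results*, arXiv:2010.13227.

[20] T. Speck, J. Bialké, A. M. Menzel and H. Löwen, *Effective Cahn–Hilliard equation for the phase separation of active Brownian particles*, Phys. Rev. Lett. 112 (2014), 218304.

[21] T. Speck, A. M. Menzel, J. Bialké and H. Löwen, *Dynamical mean-field theory and weakly non-linear analysis for the phase separation of active Brownian particles*, J. Chem. Phys. 142 (2015), 224109.

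[22] E. Tjhung, C. Nardini and M. E. Cates, *Cluster phases and bubbly phase separation in active fluids: reversal of the Ostwald process*, Phys. Rev. X 8 (2018), 031080.
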